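\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The Growth of Erd\H{o}s--Szekeres Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Erd\H{o}s--Szekeres products of a sequence of positive integers $a_1<a_2<\cdots$ have maximum modulus
$$
M_n=\max_{|z|=1}\prod_{j=1}^n|1-z^{a_j}|.
$$
There is an absolute constant $C$ such that, for every sequence and every $L\geq 2$, at most $L^C$ indices $n$ satisfy $M_n\leq e^L$. In particular, there is an absolute $c>0$ such that
$$
M_n>\exp(n^c)
$$
for almost all $n$. If $a_j$ is a nonconstant polynomial in $j$, then $M_n$ grows exponentially.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}
The Erd\H{o}s--Szekeres products of a sequence of positive integers $a_1,a_2,\dots$ are the polynomials
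\begin{equation}
\label{product}
P_n(z)=(1-z^{a_1})(1-z^{a_2})\cdots(1-z^{a_n}),
\end{equation}
and their size is measured by
\begin{equation}
\label{maximum}
M_n=\max_{|z|=1}|P_n(z)|.
\end{equation}

In 1959, Erd\H{o}s and Szekeres \cite{ES} asked how small $M_n$ can be, and proved that
\begin{equation}
\label{ESbound}
M_n\geq\sqrt{2n}.
\end{equation}
Tang \cite{T} recently raised this to $2\sqrt n$. Erd\H{o}s asked whether $\log M_n$ must be as large as a power of $n$ \cite[Problem 256]{Bl}. If the exponents may repeat, the answer is no: after work of Atkinson \cite{At} and Odlyzko \cite{O}, Belov and Konyagin \cite{BK} found, for each $n$, exponents with $\log M_n\ll(\log n)^4$. For distinct exponents the question has remained open. Here Bourgain and Chang \cite{BC} gave examples with $\log M_n\leq n^{1/2+o(1)}$, and lower bounds when the exponents nearly fill $\{1,\dots,N\}$ or contain a large dissociated set. Along a fixed sequence, $M_n$ is known to grow exponentially when $a_j=j$ \cite{S,W}, and, by work of Bell, Borwein and Richmond \cite{BBR}, when $a_j$ is $j^k$ or a quadratic in $j$. For an arbitrary increasing sequence, we know of no published lower bound of larger order than $\sqrt n$, even for infinitely many $n$.

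We show that, along every strictly increasing sequence, the growth that Erd\H{o}s asked about occurs for almost all $n$. For example, there is an absolute constant $c>0$ such that every such sequence satisfies
\begin{align}
M_n&>\exp(n^c)\quad\text{for all but $O(\sqrt x)$ of the integers $n\leq x$, and}\label{almostall}\\
M_n^*&>\exp(n^c)\quad\text{for all large $n$},\label{rearranged}
\end{align}
where $M_1^*\leq M_2^*\leq\cdots$ are the numbers $M_n$ arranged in order of size. Neither statement holds with $c>1/2$. We do not rule out the exceptional indices in (\ref{almostall}), so the question for a single product stays open.

The closest results are the polynomial bounds in Chowla's cosine problem due to Bedert \cite{B} and to Jin, Milojevi\'c, Tomon and Zhang \cite{JMTZ}. They do not apply to $\log|P_n|$, which has infinitely many distinct Fourier coefficients, but we borrow a convolution device from \cite{B}. We also use the one-sided spectrum created by cutting a series, an idea that goes back to Helson's theorem on nonnegative partial sums \cite{H}.

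Section \ref{background} collects the lemmas we need. In Section \ref{MainThm} we prove Theorem \ref{mainthm}, which contains (\ref{almostall}) and (\ref{rearranged}). Section \ref{polynomials} extends the exponential growth found in \cite{BBR} to all nonconstant polynomials. The last section lists what is left open.

\section{Background Lemmas}
\label{background}

We write $e(x)=e^{2\pi ix}$. Integrals, norms and convolutions are taken over $\mathbb R/\mathbb Z$, and $\widehat u(\nu)=\int u(x)e(-\nu x)\,dx$. In this section and the next, all implied constants are absolute.

Fix a sequence $a_1<a_2<\cdots$ of positive integers and a real number $L$ exceeding a large absolute constant. Call an index $m\geq1$ \emph{small} if $M_m\leq e^L$. By (\ref{ESbound}) there are finitely many small indices. We suppose that there is at least one, and let $n$ be the largest. Thus
\begin{equation}
\label{nbound}
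2n\leq e^{2L}.
\end{equation}
For each small index $m$, the function
\begin{equation}
\label{Gdef}
G_m(x)=2L-2\log|P_m(e(x))|=2L+\sum_{j=1}^m\sum_{k\neq0}\frac{e(ka_jx)}{|k|}
\end{equation}
is nonnegative. The series converges in $L^2$, and
\begin{equation}
\label{Gcoeff}
\|G_m\|_1=\widehat G_m(0)=2L,\qquad
\widehat G_m(\nu)=\sum_{j\leq m,\ a_j\mid\nu}\frac{a_j}{|\nu|}\quad(\nu\neq0).
\end{equation}

A finite set $D$ of integers is \emph{dissociated} if the only relation $\sum_{a\in D}\varepsilon_aa=0$ with all $\varepsilon_a\in\{0,1,-1\}$ is the trivial one. Rudin's inequality \cite[Section 4.5]{TV} states that for such a set,
\begin{equation}
\label{rudin}
\Big\|\sum_{a\in D}e(ax)\Big\|_p\ll\sqrt{p|D|}\qquad(p\geq2).
\end{equation}
Our first lemma is a version of \cite[Proposition 1.3]{BC}, and the short proof we give follows the same plan.

\begin{lemma}
\label{lemma1}
Every dissociated subset of $\{a_1,\dots,a_n\}$ has at most $L^6$ elements.
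\end{lemma}

\begin{proof}
Let $F(x)=\sum_{j\leq n}2\cos(2\pi a_jx)$. By (\ref{Gdef}) and M\"obius inversion,
$$
\sum_{d\leq n^4}\frac{\mu(d)}{d}\big(G_n(dx)-2L\big)=F(x)+\sum_{j=1}^n\rho(a_jx),
$$
where
$$
\rho(x)=\sum_{k>n^4}\frac{2\cos(2\pi kx)}{k}\sum_{d\mid k,\ d\leq n^4}\mu(d).
$$
The inner sum is $O(k^{1/4})$ by the divisor bound, so $\|\rho\|_2\ll1/n$. Since $\|G_n-2L\|_1\leq4L$, it follows from (\ref{nbound}) that
$$
\|F\|_1\ll L(1+\log n)+1\ll L^2.
$$
Now let $D$ be a dissociated subset. We apply H\"older's inequality and (\ref{rudin}) with $p=L$. As $\|F\|_\infty=2n\leq e^{2L}$, we obtain
$$
|D|=\int F(x)\sum_{a\in D}e(-ax)\,dx\ll\|F\|_1^{1-1/L}\|F\|_\infty^{1/L}\sqrt{L|D|}\ll L^{5/2}|D|^{1/2}.
$$
Hence $|D|\ll L^5$, which suffices because $L$ is large.
\end{proof}

The next two lemmas are consequences of Lemma \ref{lemma1}. The passage from prime factors to dissociated sets in the first of them also appears in \cite{BC}.

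\begin{lemma}
\label{lemma2}
There is an absolute constant $C_1$ such that $0\leq\widehat G_m(\nu)\leq C_1\log L$ for every small $m$ and every $\nu\neq0$.
\end{lemma}

\begin{proof}
By (\ref{Gcoeff}), $\widehat G_m(\nu)=\sum_{k\in K}1/k$, where $K$ is the set of integers $|\nu|/a_j$ with $j\leq m$ and $a_j\mid\nu$. Since $|K|\leq n$, the terms with $k>n$ contribute at most $1$.

Choose $k_1,k_2,\dots,k_s$ in $K\cap[1,n]$, for as long as possible, so that each $k_i$ has a prime factor dividing none of its predecessors. There is no nontrivial relation $\sum\varepsilon_i/k_i=0$ with $\varepsilon_i\in\{0,1,-1\}$, because the last nonzero term would have a prime in its denominator that occurs in no other. So the numbers $|\nu|/k_i$ are dissociated, and $s\leq L^6$ by Lemma \ref{lemma1}.

Let $\mathcal P$ be the set of primes dividing $k_1\cdots k_s$. Then $|\mathcal P|\leq s\log_2n\leq3L^7$, and every element of $K\cap[1,n]$ has all its prime factors in $\mathcal P$. Therefore
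$$
\widehat G_m(\nu)\leq1+\prod_{p\in\mathcal P}\Big(1-\frac1p\Big)^{-1}.
$$
For a given value of $|\mathcal P|$, the product is largest when $\mathcal P$ consists of the smallest primes. By Mertens's theorem it is $O(\log L)$.
\end{proof}

\begin{lemma}
\label{lemma3}
The set $\{1,\dots,n\}$ can be divided into at most $5L^6$ intervals, for each of which there is an $N>0$ such that $N<a_j\leq5N/4$ for all $j$ in the interval.
\end{lemma}

\begin{proof}
Group the indices $j$ according to the integer $i$ with $(5/4)^i<a_j\leq(5/4)^{i+1}$. If $t$ values of $i$ occur, then at least $t/5$ of them lie in one residue class modulo $5$. Choose one $a_j$ for each of these. Each chosen number is more than $(5/4)^4>2$ times the previous one, so they form a dissociated set. Lemma \ref{lemma1} gives $t\leq5L^6$.
\end{proof}

We refer to the intervals of Lemma \ref{lemma3} as \emph{ranges}. A \emph{segment} is a sum
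\begin{equation}
\label{segment}
S(x)=\sum_{m<j\leq m'}e(a_jx),
\end{equation}
where $m\leq m'$ are small indices in the same range. Its \emph{length} is $m'-m=\|S\|_2^2$. The use of $|T|*|T|$ in the following proof is taken from Bedert \cite{B}.

\begin{lemma}
\label{lemma4}
Put $H=4C_1\log L+1$. If $S$ is a segment, then
\begin{equation}
\label{onesegment}
\|S\|_1\leq8L.
\end{equation}
If, moreover, $T$ is a segment of length $\ell\geq(8L)^3$, then
\begin{equation}
\label{twosegments}
\|ST\|_1\leq H\ell.
\end{equation}
\end{lemma}

\begin{proof}
Let $S$ be as in (\ref{segment}), and let $N$ belong to its range as in Lemma \ref{lemma3}. Define
$$
v(t)=\frac32\Big(1-\frac{|t-9N/8|}{3N/8}\Big)_+-\frac12\Big(1-\frac{|t-9N/8|}{N/8}\Big)_+,
\qquad V(x)=\sum_{\nu\in\mathbb Z}v(\nu)e(\nu x).
$$
Then $v=1$ on $[N,5N/4]$ and $v=0$ outside $(3N/4,3N/2)$. A triangle function of height $1$ is the Fourier transform of a modulated Fej\'er kernel of norm $1$ in $L^1(\mathbb R)$. Hence $\|V\|_1\leq2$ by Poisson summation.

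For $m<j\leq m'$ we have $v(a_j)=1$, while $v(ka_j)=0$ for every integer $k\neq1$. So (\ref{Gdef}) gives $S=V*(G_{m'}-G_m)$. Because $G_m$ and $G_{m'}$ are nonnegative,
$$
|S|\leq W:=|V|*(G_m+G_{m'}).
$$
By (\ref{Gcoeff}) and Lemma \ref{lemma2},
$$
\widehat W(0)\leq8L,\qquad|\widehat W(\nu)|\leq4C_1\log L\quad(\nu\neq0).
$$
The first of these bounds proves (\ref{onesegment}).

Next put $\phi=|T|$. The Fourier coefficients of $T$ are $0$ or $1$, so $T=T*T$ and $|T|\leq\phi*\phi$. Applying Parseval's identity, and then (\ref{onesegment}) to $T$, we find
\begin{align*}
\|ST\|_1&\leq\int W\cdot(\phi*\phi)=\sum_\nu\widehat W(-\nu)\widehat\phi(\nu)^2\\
&\leq4C_1(\log L)\|\phi\|_2^2+8L\|\phi\|_1^2\\
&\leq4C_1(\log L)\ell+(8L)^3\leq H\ell.\qedhere
\end{align*}
\end{proof}

We next need a weight that is bounded on a given set of small measure, is large at most other points, and has a bounded conjugate function. The construction is a classical one (cf. \cite[Chapter VII]{Z}).

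\begin{lemma}
\label{lemma5}
Let $E\subset\mathbb R/\mathbb Z$ have measure $|E|$, and let $\Lambda\geq1$. There is a measurable function $B$ such that
\begin{enumerate}
\item[(a)] $0\leq B\leq\log(2\Lambda)$ almost everywhere;
\item[(b)] $B\leq\log2$ almost everywhere on $E$;
\item[(c)] $\int(\log\Lambda-B)_+\leq\Lambda|E|$;
\item[(d)] $\left|\int B\re\Phi\right|\leq\frac\pi2\|\Phi\|_1$ for every trigonometric polynomial $\Phi$ whose frequencies are all positive.
\end{enumerate}
\end{lemma}

\begin{proof}
For $|z|<1$, let
$$
U(z)=\int\frac{e(t)+z}{e(t)-z}\,\big(1+\Lambda1_E(t)\big)\,dt,\qquad Q(z)=1+\frac{\Lambda}{U(z)}.
$$
Then $U$ lies in the Hardy space $H^2$, $\re U\geq1$, and $U(0)=1+\Lambda|E|$. The boundary values of $U$ have real part $1+\Lambda1_E$. Let $B$ be the boundary function of $\log|Q|$.

We have $\re Q\geq1$ and $|Q|\leq1+\Lambda$, which gives (a). On $E$ we have $|U|\geq\Lambda$, which gives (b). Since $\re(1/U)>0$, we also have $|Q|\geq\Lambda/|U|$, and so $(\log\Lambda-B)_+\leq\log|U|$. The function $\log U$ belongs to $H^2$, because $0\leq\log|U|\leq|U|$ and $|\arg U|\leq\pi/2$. Hence
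$$
\int\log|U|=\log U(0)\leq\Lambda|E|,
$$
and (c) follows. Finally, $\log Q$ is bounded and analytic, so $\int\Phi\log Q=0$. Taking real parts gives
$$
\int B\re\Phi=\int(\arg Q)\im\Phi,
$$
and $|\arg Q|\leq\pi/2$ yields (d).
\end{proof}

The last lemma compares the logarithmic size of this weight with the logarithmic bound $H$ of Lemma \ref{lemma4}.

\begin{lemma}
\label{lemma6}
Let $m_0<m_1<\dots<m_r$ be small indices in one range, with $m_i-m_{i-1}\geq(8L)^3$ for $1\leq i\leq r$. For $h>0$, let
$$
I=\{i:h/2<m_i-m_{i-1}\leq h\}.
$$
Then $|I|\leq L^{C_2}$, where $C_2$ is an absolute constant.
\end{lemma}

\begin{proof}
We may assume that $|I|\geq512L^2$. Let $S$ be the segment from $m_0$ to $m_r$. For $i\in I$, cut it at $m_{i-1}$ and $m_i$ to obtain
$$
S=S_i^-+T_i+S_i^+.
$$
All three pieces are segments, and $T_i$ has length $\ell_i=m_i-m_{i-1}$. Put
$$
Y=\sum_{i\in I}T_i,\qquad w=\sum_{i\in I}\ell_i=\|Y\|_2^2,\qquad
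\Phi=\sum_{i\in I}\Big(T_i\overline{S_i^-}+S_i^+\overline{T_i}\Big).
$$
Then
\begin{equation}
\label{identity}
\sum_{i\in I}|T_i|^2=\re(S\overline Y)-\re\Phi.
\end{equation}
Since the $a_j$ increase, every frequency of $\Phi$ is positive. Moreover, (\ref{twosegments}) shows that
\begin{equation}
\label{norms}
\|SY\|_1\leq Hw,\qquad\|\Phi\|_1\leq2Hw.
\end{equation}

Now define
$$
E=\Big\{x:|Y(x)|>\frac{w}{16L}\Big\},\qquad\Lambda=\frac{w}{256L^2h}.
$$
Chebyshev's inequality gives $|E|\leq256L^2/w$, so $\Lambda|E|\leq1/h$. As $w>|I|h/2$, we also have
\begin{equation}
\label{lambda}
\Lambda>\frac{|I|}{512L^2}\geq1.
\end{equation}
We integrate (\ref{identity}) against the function $B$ of Lemma \ref{lemma5}.

The left side of (\ref{identity}) has integral $w$ and is at most $\sum_{i\in I}\ell_i^2\leq hw$ everywhere. So, by (c),
\begin{equation}
\label{first}
\int B\sum_{i\in I}|T_i|^2\geq w\log\Lambda-hw\Lambda|E|\geq w(\log\Lambda-1).
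\end{equation}
By (\ref{onesegment}), the integral of $|SY|$ over the complement of $E$ is at most $w/2$. Thus (a), (b) and (\ref{norms}) give
\begin{equation}
\label{second}
\int B\,|SY|\leq Hw\log2+\frac w2\log(2\Lambda).
\end{equation}
Lastly, by (d) and (\ref{norms}),
\begin{equation}
\label{third}
\Big|\int B\re\Phi\Big|\leq\pi Hw.
\end{equation}
Combining (\ref{identity}) with (\ref{first})--(\ref{third}) and dividing by $w$, we obtain
$$
\log\Lambda-1\leq\tfrac12\log(2\Lambda)+(\pi+\log2)H.
$$
Hence $\log\Lambda\ll H\ll\log L$, and the lemma follows from (\ref{lambda}).
\end{proof}

\section{The Main Theorem}
\label{MainThm}

Lemma \ref{lemma6} limits the number of gaps of any one size between small indices. By (\ref{nbound}) there are few sizes to consider, and this bounds the number of small indices.

\begin{theorem}
\label{mainthm}
There is an absolute constant $C$ such that, for every sequence of positive integers $a_1<a_2<\cdots$ and every $L\geq2$,
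$$
\#\{m\geq1:M_m\leq e^L\}\leq L^C.
$$
\end{theorem}

\begin{remark}
Statements (\ref{almostall}) and (\ref{rearranged}) hold with $c=1/(2C)$. Take $L=x^c$ for the first and $L=n^c$ for the second.
\end{remark}

\begin{proof}[Proof of Theorem \ref{mainthm}]
The left side is nondecreasing in $L$. After enlarging $C$, we may therefore assume that $L$ is as large as Section \ref{background} requires. Let $J\geq1$ be the number of small indices.

By Lemma \ref{lemma3}, some range contains at least $J/(5L^6)$ small indices. Put $t=\lceil(8L)^3\rceil$ and keep every $t$th of them, beginning with the first. This gives small indices $m_0<\dots<m_r$ in one range, with
$$
m_i-m_{i-1}\geq(8L)^3\qquad\text{and}\qquad r+1\geq\frac{J}{5L^6t}.
$$
By (\ref{nbound}), each difference $m_i-m_{i-1}$ lies in one of the intervals $(2^{s-1},2^s]$ with $1\leq s\leq3L$. By Lemma \ref{lemma6}, each of these intervals accounts for at most $L^{C_2}$ values of $i$. Therefore $r\leq3L^{C_2+1}$, and
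$$
J\leq5L^6t\,(3L^{C_2+1}+1)\ll L^{C_2+10}.\qedhere
$$
\end{proof}

The bound has the right shape, as a standard example from the cosine problem shows. Let $a_1<a_2<\cdots$ be the numbers $3^s-3^i$ with $0\leq i<s$. If $a_n=3^s-3^i$, then $s\ll\sqrt n$. The first $n$ terms consist of all positive differences of $1,3,\dots,3^{s-1}$ and at most $s$ further numbers, so
$$
\sum_{j=1}^n\cos(2\pi a_jx)\geq\frac12\Big(\Big|\sum_{i<s}e(3^ix)\Big|^2-s\Big)-s\geq-\frac{3s}2.
$$
We now argue as in \cite{At,O}. For $|z|=1$ and $0<\rho<1$,
\begin{equation}
\label{radial}
|1-\rho z|^2=(1-\rho)^2+\rho|1-z|^2.
\end{equation}
With $\rho=n/(n+1)$, this gives
$$
\log|P_n(e(x))|\leq\frac n2\log\frac1\rho-\sum_{k=1}^\infty\frac{\rho^k}{k}\sum_{j=1}^n\cos(2\pi ka_jx)\leq\frac12+\frac{3s}2\log(n+1).
$$
Thus $\log M_n\ll\sqrt n\log(n+1)$ for every $n$. In particular, the constant $C$ in Theorem \ref{mainthm} cannot be less than $2$.

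\section{An Infinite Family of Sequences With Exponential Growth}
\label{polynomials}

The example just given shows that an increasing sequence need not have exponential growth. Polynomial sequences always do. For $j^k$ and for quadratics this is the theorem of Bell, Borwein and Richmond \cite{BBR}. In the general case we sort the factors of $P_n$ by the residue of $j$ modulo a suitable prime $p$, and evaluate near a $p$th root of unity.

\begin{theorem}
\label{polythm}
Let $A\in\mathbb Q[X]$ be a nonconstant polynomial that maps positive integers to positive integers, and let $a_j=A(j)$. Then there is a constant $c_A>0$ such that $M_n\geq\exp(c_An)$ for all large $n$.
\end{theorem}

\begin{remark}
Since $M_n\leq2^n$, it follows that $\log M_n$ has exact order $n$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{polythm}]
Suppose first that $A(X)=\alpha X+\beta$. Dividing the exponents by a common factor does not change $M_n$, so we may assume that $\gcd(\alpha,\beta)=1$. If $\alpha>1$, some $\alpha$th root of unity $z$ has $|1-z^\beta|\geq\sqrt3$, and hence $M_n\geq3^{n/2}$. If $\alpha=1$, then
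$$
\frac1n\log\Big|P_n\Big(e\Big(\frac5{6n}\Big)\Big)\Big|\longrightarrow\frac65\int_0^{5/6}\log(2\sin\pi t)\,dt.
$$
The limit is positive, because the integral over $[0,1]$ vanishes and the integrand is negative on $(5/6,1)$.

Now let $A$ have degree $k\geq2$. From here on, implied constants may depend on $A$. The polynomial $A(X)^2-A(Y)^2$ has at least three distinct irreducible factors over $\overline{\mathbb Q}$. These are $X-Y$, a factor of $(A(X)-A(Y))/(X-Y)$, and a factor of $A(X)+A(Y)$. The first two differ because $A'\neq0$, and the third differs from both because $A(X)$ and $A(Y)$ are coprime.

Let $p$ be a large prime that splits completely in a number field containing the coefficients of these factors. There are infinitely many such primes. The factors reduce to three distinct absolutely irreducible curves over $\mathbb F_p$. Each has $p+O(\sqrt p)$ points by Weil's theorem \cite{Sch}, and any two meet in $O(1)$ points. For $v\in\mathbb F_p^\times$, let $s(v)$ be the number of $j\in\mathbb F_p$ with $A(j)=\pm v$. Then $\sum_vs(v)=2p+O(1)$, while
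$$
\sum_vs(v)^2=2\,\#\{(i,j)\in\mathbb F_p^2:A(i)^2=A(j)^2\neq0\}\geq6p-O(\sqrt p).
$$
So if $\bar s$ denotes the mean of $s$,
\begin{equation}
\label{variance}
\sum_v(s(v)-\bar s)^2\geq2p-O(\sqrt p).
\end{equation}

For $b\in\mathbb F_p^\times$, define
$$
T(b)=\sum_{j\in\mathbb F_p,\ A(j)\neq0}\log\Big|1-e\Big(\frac{bA(j)}p\Big)\Big|
=\frac12\sum_vs(v)\log\Big|1-e\Big(\frac{bv}p\Big)\Big|.
$$
We need three facts about $T$. First, $\prod_v(1-e(v/p))=p$, and so
\begin{equation}
\label{mean}
\sum_bT(b)\geq0.
\end{equation}

Second, every even nonprincipal character $\chi$ modulo $p$ satisfies
$$
\Big|\sum_v\chi(v)\log|1-e(v/p)|\Big|=\sqrt p\,|L(1,\chi)|\gg p^{2/5}.
$$
This is Dirichlet's formula for $L(1,\chi)$, combined with the bound $|L(1,\chi)|\gg p^{-1/10}$ of Landau and Siegel \cite[Chapters 9 and 11]{MV}. Now $T$ is a multiplicative convolution, and $s$ is even. Parseval's identity on $\mathbb F_p^\times$ and (\ref{variance}) therefore give
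\begin{equation}
\label{meansquare}
\sum_bT(b)^2\gg p^{4/5}\sum_v(s(v)-\bar s)^2\gg p^{9/5}.
\end{equation}

Third, apply (\ref{radial}) with $\rho=1-p^{-2}$. We have $|1-e(v/p)|\geq4/p$ for $v\neq0$, and $A$ has at most $k$ roots modulo $p$. Hence
$$
T(b)=-\sum_{m=1}^\infty\frac{\rho^m}{m}\re\sum_{j\in\mathbb F_p}e\Big(\frac{mbA(j)}p\Big)+O(\log p).
$$
When $p\nmid m$, the inner sum has modulus at most $(k-1)\sqrt p$ by Weil's bound \cite{Sch}. The terms with $p\mid m$ contribute $O(\log p)$. Thus
\begin{equation}
\label{sup}
|T(b)|\ll\sqrt p\log p.
\end{equation}

From (\ref{meansquare}) and (\ref{sup}) we get $\sum_b|T(b)|\gg p^{13/10}/\log p$. By (\ref{mean}), the positive values of $T$ make up at least half of this sum. If $p$ is large, there is therefore a $b$ with
\begin{equation}
\label{largeT}
T(b)\geq p^{1/4}.
\end{equation}

We evaluate $P_n$ at $e(x)$, where
$$
x=\frac bp+\frac1{p^3\max_{j\leq n}a_j}.
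$$
Let $j\leq n$. If $p\nmid a_j$, then
$$
\log|1-e(a_jx)|=\log|1-e(ba_j/p)|+O(p^{-2}).
$$
If $p\mid a_j$, then $|1-e(a_jx)|\gg p^{-3}(j/n)^k$, because $a_j\asymp j^k$. The indices of this second kind lie in at most $k$ residue classes modulo $p$, and the sum of $\log(j/n)$ over one class is $-n/p+O(\log n)$. Adding up, we find that for fixed $p$,
$$
\liminf_{n\to\infty}\frac{\log M_n}{n}\geq\frac{T(b)-O(\log p)}{p}.
$$
By (\ref{largeT}), the right side is positive once $p$ is large enough in terms of $A$.
\end{proof}

\section{Conclusion}
Our results leave several questions unanswered.

\begin{itemize}

\item Theorem \ref{mainthm} allows a thin set of exceptional indices. Is $M_n>\exp(n^c)$ for every large $n$ and every choice of $n$ distinct exponents? Our proof compares many small products from one sequence, and it does not give this.

\vskip .2in

\item The constant $C$ in Theorem \ref{mainthm} is at least $2$. Does every $C>2$ work when $L$ is large?

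\vskip .2in

\item The exponents must be distinct for Lemmas \ref{lemma2} and \ref{lemma4} to hold as stated. The construction of Belov and Konyagin uses different exponents for each $n$. How slowly can $M_n$ grow along a single nondecreasing sequence?

\vskip .2in

\item In the setting of Theorem \ref{polythm}, does $M_n^{1/n}$ always converge, and how does the limit depend on $A$?

\end{itemize}

\end{document}
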